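\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Roman{maintheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cX}{\mathcal X}
\newcommand{\cV}{\mathcal V}
\newcommand{\cE}{\mathcal E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\step}[1]{\medskip\noindent\emph{#1}}
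\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\supp}{supp}

\title[The Stokes conjecture with vorticity]{The Stokes conjecture with vorticity for free surfaces of arbitrary topology}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35R35, 35B60, 76B15}

\begin{document}

\begin{abstract}
We classify the stagnation points of two-dimensional steady gravity water waves for every Lipschitz vorticity function $f$, with no assumption on the topology of the free surface. After the recent exclusion of cusps, two questions about horizontally flat points remained in the theory of V\u{a}rv\u{a}ruc\u{a} and Weiss:
\begin{itemize}
\item whether infinitely many air bubbles can create such a point;
\item what the flow looks like there when the vorticity does not vanish on the surface, so that their frequency formula does not apply.
\end{itemize}
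We answer both. If $f(0)\ge0$, every stagnation point of a weak solution is an isolated $120^\circ$ corner. If $f(0)<0$, the only other possibility is the laminar profile $\frac12|f(0)|x_2^2$, and it occurs.

The proof combines a quadratic blow-up at flat points with a balance law and a doubling estimate for the energy carried by a row of small bubbles.
\end{abstract}

\maketitle

\section{Introduction}

Near its highest level, a steady two-dimensional gravity water wave with vorticity is described by a stream function $u\ge0$ that solves
\begin{equation}\label{eq.problem}
\left\{\begin{aligned}
\Delta u&=-f(u)&&\text{in }\Omega\cap\{u>0\},\\
|\nabla u|^2&=x_2&&\text{on }\Omega\cap\partial\{u>0\}.
\end{aligned}\right.
\end{equation}
Here $\Omega\subset\R^2$ is open, $x_2$ measures depth, and $f$ is the vorticity function. The water occupies $\{u>0\}$ and the air occupies $\{u=0\}$. The free boundary points on $\{x_2=0\}$ are the stagnation points. Stokes \cite{Sto80} conjectured that the surface has a corner of $120^\circ$ at each of them. For isolated stagnation points of symmetric monotone waves, this was proved in \cite{AFT82,Plo82} when $f=0$ and in \cite{Var09} when $f\ge0$ near the surface.

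V\u{a}rv\u{a}ruc\u{a} and Weiss \cite{VW11,VW12} removed these structural assumptions. They work under the growth condition
\begin{equation}\label{eq.growth}
|\nabla u|^2\le C_0x_2^+\quad\text{locally in }\Omega,
\end{equation}
which for $f=0$ is now known to be automatic \cite{DYZ26}. They show that the weighted density
\begin{equation}\label{eq.density}
M_{x^0}(0^+)=\lim_{r\to0^+}r^{-3}\int_{B_r(x^0)}x_2^+\chi_{\{u>0\}}\,dx
\end{equation}
at a stagnation point has three possible values. One is that of the Stokes corner. The value $0$ defines a \emph{cusp}, and the full value $2/3$ defines a \emph{horizontally flat point}. Extending \cite{VW11,McC25}, Du, Pu and Yang \cite{DPY26} excluded cusps for every continuous $f$ by an isoperimetric argument. What remains of the conjecture therefore concerns flat points.

The results in the literature that exclude flat points all restrict the topology of the air. For $f=0$, the air is assumed to have finitely many components \cite{VW11,DYZ26}. With vorticity, the free surface is assumed to be an injective curve, and $f$ must be nonnegative near $0$, or satisfy $|f(s)|\le Cs$ \cite{VW12}, or belong to the logarithmic class of \cite{DY26}. Without the restriction, and when $|f(s)|\le Cs$, the frequency formula shows that a normalized blow-up at a flat point is $\rho^N|\sin N\vartheta|$ with $N\ge2$. The interior nodal rays of this function might be traced by infinitely many bubbles. The introduction of \cite{VW11} leaves this possibility open:
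\begin{quotation}\itshape
\dots\ there seems to be no obvious reason precluding the scenario in Figure~1 with an infinite number of air components \dots
\end{quotation}
The first aim of this paper is to exclude that scenario for every Lipschitz $f$. No argument near a single piece of the ray can do so by compactness alone, because the periodic rows of hollow vortices of \cite{BSS76} are classical solutions that converge to a wedge $\alpha|x_1|$ of any small slope; see \cite[Section 3.1]{KW25}. Moreover, the bubbles could be smaller than every power of their distance to the stagnation point.

The second aim is to treat $f(0)\ne0$, which includes constant vorticity. This case lies outside the frequency formulas of \cite{VW12,DY26}. The barrier argument used there for $f\ge0$ needs a cone free of air, which is exactly what we do not have. When $f(0)>0$ the function $u$ is not subharmonic, and even its vanishing to infinite order has to be excluded.

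Our approach is as follows. We first show that a flat point has a unique nonzero homogeneous blow-up, which is either laminar or has a nodal ray. Near such a ray we compare $u$ with the functions $|h|$, where $h$ is an exact sign-changing flow. After the best choice of $h$, the remaining energy concentrates on the ray, and its density $g$ obeys the balance law
\begin{equation}\label{eq.lawintro}
\Bigl(\frac g\alpha\Bigr)'=\frac{s}{4\alpha}\Bigl(\log\frac{x_2}{\alpha^2}\Bigr)',\qquad 0\le s\le Cg .
\end{equation}
Here $\alpha$ is the slope of the blow-up on the ray and $s$ is the weighted density of air. The vorticity does not appear. The law prevents $g/\alpha$ from decreasing towards the stagnation point, whereas convergence of the blow-up requires it to decay. A doubling estimate makes this argument valid however small the bubbles are.

Several ingredients come from earlier work. The perimeter bound, and the idea of combining it with the isoperimetric inequality, are from \cite{DPY26}. The frequency computation and the use of \cite{Del91,EM94} follow \cite{VW11,VW12}. The use of Weiss functionals of arbitrarily high degree is adapted from the work of Soave, Weth and Terracini on sublinear equations \cite{SW18,ST18}. The $L^2$ excess and the variations that preserve a singular model are in the spirit of Simon \cite{Sim93}.

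Section~\ref{sec.main} states the results and Section~\ref{sec.prelim} collects the local tools. Section~\ref{sec.ray} proves the rigidity along a nodal ray. Section~\ref{sec.proof} finds the blow-up at a flat point and completes the proofs.

\section{Main results}\label{sec.main}

Throughout, $f$ is locally Lipschitz on $[0,\infty)$ and $F(s)=\int_0^sf$. Since all statements are local, we may take $f$ globally Lipschitz. Polar coordinates are denoted by $(\rho,\vartheta)$.

\begin{definition}[Variational solutions, \cite{VW12}]
A function $u\in W^{1,2}_\loc(\Omega)\cap C^0(\Omega)\cap C^2(\{u>0\})$ is a \emph{variational solution} of \eqref{eq.problem} if $u\ge0$, $u=0$ in $\{x_2\le0\}$, and
\begin{equation}\label{eq.stat}
\int_\Omega(|\nabla u|^2-2F(u))\Div\xi-2\nabla u\,D\xi\,\nabla u+\chi_{\{u>0\}}\Div(x_2\xi)=0
\end{equation}
for all $\xi\in C^1_c(\Omega;\R^2)$. Its set of \emph{stagnation points} is $\mathcal S^u=\Omega\cap\partial\{u>0\}\cap\{x_2=0\}$.
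\end{definition}

\begin{definition}[Weak solutions]
We call a variational solution \emph{weak} if, at $\cH^1$-almost every point of $\partial\{u>0\}\cap\{x_2>0\}$, the limit of $|\nabla u|^2$ from within $\{u>0\}$ equals $x_2$.
\end{definition}

The weak solutions of \cite{VW11,VW12} that satisfy \eqref{eq.growth} belong to this class. It places no restriction on the number or the shape of the air components. The Stokes corner flow is
\[
u_{\rm St}=\tfrac{\sqrt2}{3}\rho^{3/2}\cos\bigl(\tfrac32(\vartheta-\tfrac\pi2)\bigr)\quad\text{for }\tfrac\pi6<\vartheta<\tfrac{5\pi}6,\qquad u_{\rm St}=0\quad\text{otherwise}.
\]

\begin{maintheorem}\label{thm.I}
Let $u$ be a variational solution of \eqref{eq.problem} satisfying \eqref{eq.growth}, and let $x^0\in\mathcal S^u$. Then one of the following holds.
\begin{enumerate}
\item[\rm(S)] \emph{Stokes corner.} As $r\to0^+$, $r^{-3/2}u(x^0+r\,\cdot)\to u_{\rm St}$ strongly in $W^{1,2}_\loc(\R^2)$ and locally uniformly.
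\item[\rm(L)] \emph{Laminar point.} We have $f(0)<0$, and $r^{-2}u(x^0+r\,\cdot)\to\frac12|f(0)|(x_2^+)^2$ strongly in $W^{1,2}_\loc(\R^2\setminus\{0\})$.
\item[\rm(D)] \emph{Dividing streamline.} In a truncated sector with vertex $x^0$ we have $u=|h|$, where $h$ is a $C^1$ solution of
\begin{equation}\label{eq.sheet}
\Delta h=-\sgn(h)f(|h|)
\end{equation}
with $\nabla h\ne0$. The set $\{h=0\}$ is a $C^1$ arc ending at $x^0$ with a non-horizontal tangent, and $|\nabla h|^2=o(x_2)$ as $x\to x^0$.
\end{enumerate}
\end{maintheorem}

In case (D) the arc encloses no air, and it belongs to the free boundary only because $u$ is required to be nonnegative. The Bernoulli condition fails on it. This leads to our main conclusion.

\begin{maintheorem}\label{thm.II}
Let $u$ be a weak solution of \eqref{eq.problem} satisfying \eqref{eq.growth}.
\begin{enumerate}[label=\rm(\roman*)]
\item If $f(0)\ge0$, then $\mathcal S^u$ is locally finite in $\Omega$ and each of its points is a Stokes corner.
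\item If $f(0)<0$, then each point of $\mathcal S^u$ is a Stokes corner or a laminar point.
\end{enumerate}
\end{maintheorem}

\begin{remark}
The sign condition is sharp. Let $f(0)<0$ and solve $w''=-f(w)$ with $w(0)=w'(0)=0$. Then $u=w(x_2^+)$ is a weak solution near the origin, and all its stagnation points are laminar; compare \cite[Remark 6.4]{VW12}. Hence the Stokes conjecture holds for all weak solutions with a given Lipschitz vorticity \emph{if and only if} $f(0)\ge0$.
\end{remark}

\begin{remark}
Case (D) does occur for variational solutions. Take $f=0$, and let $h$ be the harmonic function near $0$ with $h=0$ and $\partial_\nu h=x_1$ on the parabola $x_2=x_1^2$. Then $h=x_1x_2+O(|x|^3)$, and $u=|h|\chi_{\{x_2>x_1^2\}}$ satisfies \eqref{eq.stat} and \eqref{eq.growth}.
\end{remark}

\begin{remark}
We do not claim that the stagnation points are isolated when $f(0)<0$. The proof is two-dimensional, and it leaves open the existence of flat points in higher dimensions.
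\end{remark}

\section{Preliminaries}\label{sec.prelim}

We use the following known results.

\begin{proposition}\label{prop.known}
Let $u$ be a variational solution satisfying \eqref{eq.growth}, and let $x^0\in\mathcal S^u$.
\begin{enumerate}[label=\rm(\roman*)]
\item \cite[Section 3]{DPY26} Near $x^0$, $\mu=\Delta u+f(u)\chi_{\{u>0\}}$ is a nonnegative measure supported on $\partial\{u>0\}$, and $\sqrt{x_2}\,|\nabla\chi_{\{u>0\}}|\le\sqrt{C_0}\,\mu$ in $\{x_2>0\}$.
\item \cite[Theorem I]{DPY26} There is $c>0$ such that $\int_{B_r(x)}x_2^+\chi_{\{u>0\}}\ge cr^3$ for all $x\in\mathcal S^u$ near $x^0$ and all small $r$.
\item \cite[Section 4]{VW12} The limit \eqref{eq.density} exists. Either {\rm(S)} holds and $M_{x^0}(0^+)=\int_{B_1}x_2^+\chi_{\{u_{\rm St}>0\}}$, or $M_{x^0}(0^+)\in\{0,2/3\}$ and $r^{-3/2}u(x^0+r\,\cdot)\to0$ strongly in $W^{1,2}_\loc$ and locally uniformly.
\end{enumerate}
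\end{proposition}

In the rest of this section and in Section~\ref{sec.ray} we work near a point with $x_2>0$, in rotated and rescaled coordinates $z=(x,y)$. We write $Q_\ell(p)=p+(-\ell,\ell)^2$ and $Q_\ell=Q_\ell(0)$. Constants may depend on $C_0$. The large constant $\Lambda\ge1$ below is fixed in Lemma~\ref{lem.air}.

\begin{definition}[Local solutions]
A \emph{local solution} is a locally Lipschitz function $u\ge0$, together with a function $f$ and an affine function $q$, such that
\[
|f(0)|+\operatorname{Lip}f\le1,\qquad q\ge\Lambda,\qquad|\nabla q|\le q,\qquad|\nabla u|^2\le C_0q,
\]
and such that, with $E=\{u=0\}$,
\begin{gather}
\mu:=\Delta u+f(u)\chi_{\{u>0\}}\ge0,\qquad\supp\mu\subset E,\qquad\sqrt q\,|\nabla\chi_E|\le\sqrt{C_0}\,\mu,\label{eq.mu}\\
\int(|\nabla u|^2-2F(u))\Div\xi-2\nabla u\,D\xi\,\nabla u=\int_E\Div(q\xi)\quad\text{for all }\xi\in C^1_c.\label{eq.inner}
\end{gather}
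\end{definition}

The class is preserved by rotations and by $u\mapsto u(p+\ell\,\cdot)/\ell$ for $\ell\le1$. For compactly supported Lipschitz $\xi$ and $\eta$, put
\begin{gather*}
M=(\Div\xi+2\eta)I-D\xi-D\xi^T,\qquad Zw=\eta w-\xi\cdot\nabla w,\\
\cB(w)=\int M\nabla w\cdot\nabla w+2w\nabla\eta\cdot\nabla w .
\end{gather*}
Testing \eqref{eq.mu} with $2\eta u$ and adding \eqref{eq.inner} gives
\begin{equation}\label{eq.B}
\cB(u)=2\int f(u)Zu+\int_E\Div(q\xi).
\end{equation}
The case $\xi=0$ yields Caccioppoli's inequality. Since also $\Delta u\ge-1-u$, an $L^2$ bound on $u$ gives interior bounds on $\sup u$, on $\|\nabla u\|_{L^2}$ and on $\mu$, independent of the size of $q$.

Our first lemma says that a flow without critical points carries no small bubbles.

\begin{lemma}\label{lem.clear}
For each $K\ge1$ there is $\eps>0$ with the following property. Let $u$ be a local solution in $B_1$. Let $\Delta h=-f(h)$, $1/K\le h\le K$ and $|\nabla h-e|\le|e|/2$ in $B_1$, for a vector $e$ with $1/K\le|e|\le K$. If $\|u-h\|_{L^2(B_1)}\le\eps$, then $u>0$ in $B_{1/2}$.
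\end{lemma}

\begin{proof}
We have $|E|\le C\eps^2$. The identity $\mu=\Delta(u-h)+f(u)\chi_{\{u>0\}}-f(h)$ then gives $\mu(B_{7/8})\le C_*\eps$. Let $\mu'$ be the restriction of $\mu$ to $B_{7/8}$, and write $u=u_0+\frac1{2\pi}\log|\cdot|*\mu'$. In $B_{7/8}$ the function $u_0-h$ has bounded Laplacian and $L^2$ norm at most $C\eps$. It is therefore small in $C^1(B_{3/4})$, and $e\cdot\nabla u_0\ge|e|^2/4$ there.

Mollify $u$ and $\mu$ in \eqref{eq.inner} and integrate by parts. The vorticity terms cancel, and we find $\int_E\Div(q\xi)=2\lim_{\delta\to0}\int\xi\cdot\nabla u_\delta\,d\mu_\delta$. Symmetrizing the contribution of the potential, as in \cite{Del91}, we obtain for $\xi$ supported in $B_{3/4}$
\[
2\int\xi\cdot\nabla u_0\,d\mu\le\Bigl|\int_E\Div(q\xi)\Bigr|+\liminf_{\delta\to0}\frac1{2\pi}\iint\frac{|\xi(z)-\xi(z')|}{|z-z'|}\,d\mu'_\delta\,d\mu'_\delta .
\]
Fix $z_0\in B_{1/2}$. Put $\rho_j=2^{-j-2}$, $B^j=B_{\rho_j}(z_0)$ and $m_j=\mu(\overline{B^j})$. Take $\xi=\varphi e$, where $\varphi$ is a cutoff equal to $1$ on $B^{j+1}$ and supported in $B_{3\rho_j/4}(z_0)$. This gives
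\[
m_{j+1}\le\frac C{\rho_j}\bigl(m_j^2+q(z_0)|E\cap B^j|\bigr)+Cm_j\Bigl(\eps+\sum_{i<j}\frac{m_i}{\rho_i}\Bigr).
\]
If $|E\cap B^j|\le\frac12|B^j|$, then the relative isoperimetric inequality and \eqref{eq.mu} give $q(z_0)|E\cap B^j|\le Cm_j^2$. For small $\eps$ it follows by induction that $m_j\le C_*\eps8^{-j}$ and $|E\cap B^j|\le\frac12|B^j|$ for all $j$. Since $z_0$ was arbitrary, $\mu(B_{1/2})=0$. Hence $u$ is $C^1$ in $B_{1/2}$, and $\nabla u(z_0)=\nabla u_0(z_0)+O(\eps)\ne0$. As $u\ge0$, this forces $u(z_0)>0$.
\end{proof}

We next introduce the comparison flows.

\begin{definition}[Sheets and references]
A \emph{sheet} is a $C^1$ solution $h$ of \eqref{eq.sheet} such that $|\nabla h-ce_1|\le c/10$ for some $c\in[\frac12,2]$. It is a \emph{reference} on $Q_\ell(p)$ if also $|h(p)|\le c\ell/10$. We write $\alpha=|\nabla h|$, $\nu=\nabla h/\alpha$, $\tau=\nu^\perp$ and $\Sigma=\{h=0\}$. A prime denotes differentiation along $\Sigma$ in the direction $\tau$.
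\end{definition}

A sheet defines the hodograph coordinates $(t,y)$ of Dubreil-Jacotin \cite{DJ34}, given by $t=h(x,y)$ and $x=X(t,y)$. In these coordinates \eqref{eq.sheet} becomes
\begin{equation}\label{eq.hodo}
\Div\mathbf a(\nabla X)=\partial_tF(|t|),\qquad\mathbf a(p)=\nabla_p\frac{1+p_2^2}{2p_1}.
\end{equation}
If $U(t,y)=u(X(t,y),y)$, then $|U_y|$ is comparable to $|\partial_\tau u|$, and the Dirichlet integral of $u$ is $\int A\nabla U\cdot\nabla U$, where
\[
A=\begin{pmatrix}(1+X_y^2)/X_t&-X_y\\-X_y&X_t\end{pmatrix}=X_t^2\,D\mathbf a(\nabla X).
\]

\begin{lemma}\label{lem.hodo}
The following hold for bounded sheets, with uniform estimates on compact subsets.
\begin{enumerate}[label=\rm(\roman*)]
\item The function $h$ and all the functions $\partial_y^kX$, $k\ge0$, belong to $C^{1,1}$. Moreover $|\nabla X_y|\le C\sup|h_y|$.
\item Two sheets with the same $f$ satisfy
\[
\|h-\tilde h\|_{C^1}+\|X-\tilde X\|_{C^{1,1/2}}\le C\|h-\tilde h\|_{L^2}.
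\]
For two references on the same square, $\|h-\tilde h\|_{L^2}\le C\bigl\||h|-|\tilde h|\bigr\|_{L^2}$.
\item Let $O$ be a smooth bounded domain, and let $\tilde X$ be bounded in $C^{1,1/2}(\overline O)$ with $\tilde X_t\ge1/4$. Suppose that $\tilde X$ solves \eqref{eq.hodo} up to an error $\Div\mathbf r$, with $\|\mathbf r\|_{C^{1/2}}$ small. Then there is an exact solution $X$ with $\|X-\tilde X\|_{C^{1,1/2}}\le C\|\mathbf r\|_{C^{1/2}}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\Delta h$ is bounded, $h$ and $X$ are $C^{1,1/2}$. The right side of \eqref{eq.hodo} does not depend on $y$ or on $X$. Thus difference quotients in $y$, and differences of two solutions, solve homogeneous uniformly elliptic equations in divergence form with $C^{1/2}$ coefficients. Schauder estimates \cite[Section 8.11]{GT01} and induction give $\partial_y^kX\in C^{1,1/2}$, the bound on $\nabla X_y$, and the estimate for $X-\tilde X$. Solving \eqref{eq.hodo} for $X_{tt}$ and differentiating in $y$ completes (i). The estimate for $h-\tilde h$ follows by inverting $X$ and $\tilde X$.

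On a horizontal line, two references have opposite signs on an interval of some length $d$, and there $|h-\tilde h|\le Cd$. On an adjacent interval of length $d/20$ they have the same sign and $|h-\tilde h|\ge d/4$. This proves the last assertion of (ii).

Part (iii) is the inverse function theorem. Indeed, the linearization $\Div(D\mathbf a(\nabla\tilde X)\nabla\,\cdot\,)$ with zero boundary values is invertible, with a uniform bound.
\end{proof}

Let $h$ be a reference on $Q_1$, and let $\eps=\|u-|h|\|_{L^2(Q_1)}$ be small. Then
\begin{equation}\label{eq.close}
\text{in }Q_{3/4},\text{ each of the sets }E\text{ and }\Sigma\text{ lies within }C\eps^{1/2}\text{ of the other.}
\end{equation}
For $E$ this is Lemma~\ref{lem.clear}, rescaled. Conversely, suppose that a disc of radius $r$ centered on $\Sigma$ misses $E$. Testing $\Delta(u-|h|)=-2\alpha\,\cH^1|_\Sigma-f(u)+f(|h|)$ with a cutoff on that disc gives $\eps\ge cr^2$.

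The next lemma bounds the air by the tangential energy. This is where $q$ has to be large.

\begin{lemma}\label{lem.air}
There are $\Lambda,C,\eps>0$ such that the following holds. If $u$ is a local solution in $Q_1$ and $h$ is a reference with $\|u-|h|\|_{L^2(Q_1)}\le\eps$, then
\[
\int_{E\cap Q_{1/2}}q\le C\int_{Q_1}(\partial_\tau u)^2 .
\]
\end{lemma}

\begin{proof}
Write $q_0=q(0)$, which is comparable to $q$ on $Q_1$. In hodograph coordinates, $\mu=\Div(A\nabla U)+X_tf(U)\chi_{\{U>0\}}$. Let $\varphi$ be an even smooth cutoff that equals $1$ on $[0,1]$, is nonincreasing on $[0,\infty)$ and vanishes beyond $2$. Fix a small absolute constant $\ell_0$. For a point $z_0=(t_0,y_0)$ of $Q_{1/2}$ and $\ell\le\ell_0$, put
\[
\Theta(\ell)=\frac1\ell\int\varphi\Bigl(\frac{t-t_0}\ell\Bigr)\varphi\Bigl(\frac{y-y_0}\ell\Bigr)d\mu .
\]
Let $\Phi(a,b)=\varphi(a)\,b\,\varphi(b)$ and $\Phi_\ell=\Phi((\cdot-z_0)/\ell)$. Since $a\varphi'(a)\le0$, we have $\ell\Theta'(\ell)\ge-\int\partial_y\Phi_\ell\,d\mu$. We freeze the Lipschitz matrix $A$ at $z_0$ and integrate by parts to get
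\[
\ell\Theta'(\ell)\ge\int U_y\Div\bigl(A(z_0)\nabla\Phi_\ell\bigr)-\frac C\ell\int_{Q_{2\ell}(z_0)}|\nabla U|-C\ell .
\]
By the pointwise and the $L^2$ bounds on $\nabla u$, the middle term is at most $C\min(\ell\sqrt{q_0},1)\le C\ell^{1/2}q_0^{1/4}$ in size. Integrating against $d\ell/\ell$ and using $\Theta(\ell_0)\le C$, we obtain
\[
\sup_{\ell\le\ell_0}\Theta(\ell)\le Cq_0^{1/4}+C\,\mathcal T(U_y)(z_0),\qquad\mathcal Tw(z_0)=\sum_{i,j}\sup_{\ell\le\ell_0}\Bigl|\int_\ell^{\ell_0}\!\!\int w\,\partial_{ij}\Phi_s\,\frac{ds}s\Bigr|.
\]
The kernels $\partial_{ij}\Phi$ are smooth, compactly supported and of mean zero. Thus $\mathcal T$ is a sum of smoothly truncated maximal singular integrals, and it is bounded on $L^2$ \cite[Chapter II]{Ste70}.

Let $z_0$ be a density point of $E$. Since $|E|$ is small, some small disc $B_r(z_0)$ satisfies $|E\cap B_r|=\frac12|B_r|$. The relative isoperimetric inequality and \eqref{eq.mu} give $\mu(B_r)\ge c\sqrt{q_0}\,r$, so $\sup\Theta\ge c\sqrt{q_0}$. If $\Lambda$ is large, it follows that $\mathcal T(U_y)\ge c\sqrt{q_0}$ almost everywhere on $E\cap Q_{1/2}$. Chebyshev's inequality finishes the proof.
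\end{proof}

Finally, variations that preserve a sheet give an identity that is quadratic in the difference.

\begin{lemma}\label{lem.identity}
Let $h$ be a sheet and $w=u-|h|$. Suppose that $Zh=0$, so that $\xi=\beta\tau$ on $\Sigma$ for some function $\beta$. Suppose also that $\alpha\eta+(\alpha\beta)'=0$ on $\Sigma$. Then
\begin{equation}\label{eq.key}
\cB(w)=2\int\bigl(f(u)-f(|h|)\bigr)Zw+\int_E\Div(q\xi).
\end{equation}
\end{lemma}

\begin{proof}
For smooth functions, the symmetric bilinear form associated with $\cB$ is
\[
\cB(w_1,w_2)=-\int(\Delta w_1\,Zw_2+\Delta w_2\,Zw_1).
\]
Hence $\cB(|h|)=\cB(h)=0$. Now let $w_1$ be a mollification of $|h|$, and recall that $\Delta|h|=-f(|h|)+2\alpha\,\cH^1|_\Sigma$. For smooth $w_2$ we obtain in the limit
\[
\cB(|h|,w_2)=\int f(|h|)Zw_2-2\int_\Sigma\alpha(\eta w_2-\beta w_2')\,d\cH^1=\int f(|h|)Zw_2 .
\]
By density this holds for $w_2=w$. Subtract twice this identity from \eqref{eq.B}, and use $Zu=Zw$.
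\end{proof}

\section{Rigidity along a nodal ray}\label{sec.ray}

In this section we show that a blow-up with a nodal ray forces case (D). We first prove the balance law \eqref{eq.lawintro} by compactness. Its error is small only relative to the excess on a larger square, so we then prove that the excess is doubling. The two results together give the rigidity.

For a reference $h$ on $Q=Q_\ell(p)$, define
\[
e(h,Q)=\int_Q\ell^{-2}(u-|h|)^2+(\partial_\tau u)^2,\qquad D(Q)=\min_he(h,Q),\qquad\cX(p,\ell)=\ell^{-2}D(Q).
\]
If a reference exists, the minimum is attained, by Lemma~\ref{lem.hodo} and Fatou's lemma. We fix a minimizer $h_{p,\ell}$ and put $\gamma(p,\ell)=\sup_{Q_{3\ell/4}(p)}|\nabla h_{p,\ell}-e_1|$.

In Lemma~\ref{lem.saw} and Proposition~\ref{prop.law}, the $u_k$ are local solutions in $Q_1$ with $u_k(0)=0$, and the $h_k$ are references with
\[
e(h_k,Q_1)\le\eps_k^2,\qquad0<\eps_k\to0 .
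\]
Passing to a subsequence, we have $f_k\to f$, $q_k/q_k(0)\to\hat q$ and $h_k\to h$ in $C^{1,1/2}_\loc$. We put $\Sigma=\{h=0\}$ and $v_k=(u_k-|h_k|)/\eps_k$. The normal derivative of $v_k$ need not be bounded in $L^2$, because the row of bubbles may be displaced from the zero line of $h_k$. The next lemma replaces such a bound.

\begin{lemma}\label{lem.saw}
Along a subsequence, $v_k\to v$ in $L^2_\loc(Q_1)$ and in $C^1_\loc(Q_1\setminus\Sigma)$. For each compact $K\subset Q_1$:
\begin{enumerate}[label=\rm(\roman*)]
\item $\nabla v\in L^2(K\setminus\Sigma)$;
\item $\int_K|h_k||\nabla v_k|^2$ is bounded, and $\eps_k^2\int_K|\nabla v_k|^2\to0$;
\item if $v=0$, then $\int_K|h_k||\nabla v_k|^2+|v_k||\nabla v_k|\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Convergence away from $\Sigma$ follows from Lemma~\ref{lem.clear} and elliptic estimates. Near $\Sigma$ we drop the index $k$, use the hodograph coordinates of $h_k$, and put $V=U-|t|$. The variable $y$ ranges over a compact interval, and $\ell_0$ is small enough for all sets below to lie in a fixed compact subset of $Q_1$.

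\step{Step 1: The good set.}
Let $R(y,\ell)=(-\ell,\ell)\times(y-\ell,y+\ell)$. For a small constant $\eps_*$, put
\[
\psi(y)=\sup\Bigl\{\ell\le\ell_0:\int_{R(y,\ell)}V^2\ge\eps_*\ell^4\Bigr\},
\]
with $\sup\emptyset=0$. Then $\psi\le C\eps^{1/2}$. For $\psi(y)\le\ell\le\ell_0$, Lemma~\ref{lem.clear} gives
\begin{equation}\label{eq.free}
U>0\quad\text{in }R(y,3\ell/4)\cap\{|t|>\ell/100\}.
\end{equation}
Let $\delta_0=\ell_0/40$. Let $G$ be the set of points $(t,y)$ with $0<|t|<\delta_0$ such that $U>0$ in $B_{|t'|/2}(t',y)$ for every $t'$ between $t$ and $\delta_0\sgn t$. By \eqref{eq.free},
\begin{equation}\label{eq.cone}
(t,y')\in G\quad\text{whenever }\psi(y)/50<|t|<\delta_0\text{ and }|y'-y|<4|t|.
\end{equation}
In the discs that define $G$ we have $\Div(A\nabla V)=-X_t(f(U)-f(|t|))$. Apply Caccioppoli's inequality to this equation and to its $y$-derivative, and sum over a covering of $G$ with bounded overlap. This gives
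\[
\int_Gt^2\bigl(|\nabla V|^2+|\nabla V_y|^2\bigr)\le C\int V^2+V_y^2\le C\eps^2 .
\]
The equation then bounds $\int_Gt^2V_{tt}^2$ in the same way. Each section $\{y=\text{const}\}$ of $G$ consists of two intervals ending at $t=\pm\delta_0$, where $|V|+|\nabla V|\le C\eps$. Hardy's inequality on these intervals yields
\begin{equation}\label{eq.good}
\int_G|\nabla V|^2\le C\eps^2 .
\end{equation}
For fixed $\delta\le\delta_0$, let $V^*_\delta(y)=\sup\{|V(t,y)|:(t,y)\in G,\ |t|<\delta\}$. By \eqref{eq.good},
\begin{equation}\label{eq.star}
\int(V_\delta^*)^2dy\le C\int\bigl(V(\delta,y)^2+V(-\delta,y)^2\bigr)dy+C\delta\eps^2,\qquad\int(V^*_{\delta_0})^2dy\le C\eps^2 .
\end{equation}

\step{Step 2: The stopping boxes.}
We claim that, for large $k$, whenever $\ell=\psi(y)>0$,
\begin{equation}\label{eq.stop}
\ell^4\le C\ell^2\int_{R(y,100\ell)}V_y^2+C\int_{\{\ell<|t|<2\ell,\ |y'-y|<\ell\}}V^2 .
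\end{equation}
If not, we rescale a sequence of counterexamples by $\ell\to0$. The rescaled references converge to a linear function, which we rotate to $\alpha_0x$. The rescaled vorticities tend to zero. The rescaled solutions $\tilde u_k$ are locally bounded in $W^{1,2}$, and $\partial_y\tilde u_k\to0$ in $L^2$. Hence their limit $\tilde u$ depends only on $x$.

We work in the limit of the rescaled boxes $R(y,3\ell)$. By \eqref{eq.free}, the convergence is $C^1$ in $\{\alpha_0|x|>1/10\}$ and $\tilde u$ is harmonic there. As the last term of \eqref{eq.stop} tends to zero after rescaling, $\tilde u=\alpha_0|x|$ in that set. If $\eps_*$ is small, Lemma~\ref{lem.air} applies on the physical square of half-side $20\ell$, and it shows that the right side of \eqref{eq.inner} tends to zero. So \eqref{eq.inner} says that the weak limit of the measures $(\partial_x\tilde u_k)^2$ is a constant, which must be $\alpha_0^2$. Then \eqref{eq.B} with $\xi=0$ gives $\Delta\tilde u^2=2\alpha_0^2$, and so $\tilde u=\alpha_0|x|$ throughout. This contradicts $\int_{R(y,\ell)}V^2=\eps_*\ell^4$, and \eqref{eq.stop} is proved.

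\step{Step 3: The bad set.}
By Vitali's lemma there are points $y_i$, with $\ell_i=\psi(y_i)$, such that the intervals of radius $100\ell_i$ about $y_i$ are disjoint and the boxes $R_i=R(y_i,501\ell_i)$ cover $\{0<|t|\le\psi(y)\}$. By \eqref{eq.cone}, these boxes cover the complement of $G$ in $\{0<|t|<\delta_0\}$. The definition of $\psi$ and Caccioppoli's inequality give
\[
\int_{R_i}V^2\le C\ell_i^4,\qquad\int_{R_i}|\nabla V|^2\le C\ell_i^2 .
\]
The last domain of integration in \eqref{eq.stop} lies in $G$. Hence, for fixed $\delta$ and large $k$,
\[
\sum\ell_i^3\le C\eps^{5/2}+C\int(V^*_\delta)^2dy\le C\eps^2 .
\]
Therefore $\sum\int_{R_i}V^2=o(\eps^2)$, $\sum\int_{R_i}|\nabla V|^2=o(1)$, and
\[
\sum\int_{R_i}|t||\nabla V|^2+|V||\nabla V|\le C\eps^{5/2}+C\int(V_\delta^*)^2dy .
\]
On $G\cap\{|t|<\delta\}$, the estimates \eqref{eq.good} and \eqref{eq.star} bound the integrals of $V^2$, $|t||\nabla V|^2$ and $|V||\nabla V|$ by $C\sqrt\delta\,\eps^2$. These bounds give the convergence in $L^2_\loc$ and (ii). Part (i) follows from \eqref{eq.good}. For (iii), use the first estimate in \eqref{eq.star}, let $k\to\infty$, and then let $\delta\to0$.
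\end{proof}

\begin{proposition}[Balance law]\label{prop.law}
Suppose that $|\nabla h-e_1|\le1/20$ in $Q_{3/4}$. Along a subsequence there are functions $g$ and $s$ on $\Sigma\cap Q_{1/2}$, with $g$ Lipschitz, such that
\begin{equation}\label{eq.law}
\Bigl(\frac g\alpha\Bigr)'=\frac s{4\alpha}\Bigl(\log\frac{\hat q}{\alpha^2}\Bigr)',\qquad0\le s\le C_1g,
\end{equation}
where $C_1$ depends only on $C_0$. If $p_k\to p\in\Sigma$, $\ell_k\to\ell>0$ and $\overline{Q_\ell(p)}\subset Q_{1/2}$, then the excess of $u_k$ satisfies
\begin{equation}\label{eq.limit}
\eps_k^{-2}D(Q_{\ell_k}(p_k))\to\int_{\Sigma\cap Q_\ell(p)}g\,d\cH^1 .
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: The linearized identity.}
Let $\bar u=|h|$, and let $\phi$ be the weak $L^2$ limit of $(f_k(u_k)-f_k(|h_k|))/\eps_k$. Then $\Delta v=-\phi$ away from $\Sigma$. We claim that for smooth compactly supported $\xi$ and $\eta$,
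\begin{equation}\label{eq.lin}
\int_{Q_1\setminus\Sigma}M\nabla\bar u\cdot\nabla v-\bar uv\Delta\eta-f(\bar u)v\Div\xi-\eta\bigl(vf(\bar u)+\bar u\phi\bigr)=0 .
\end{equation}
Write \eqref{eq.B} in the form
\[
\int M\nabla u\cdot\nabla u-u^2\Delta\eta-2F(u)\Div\xi-2\eta uf(u)=\int_E\Div(q\xi).
\]
The same identity holds for $|h_k|$ with right side $0$. Subtract the two and divide by $2\eps_k$. The right side is $O(\eps_k)$, by \eqref{eq.close} and Lemma~\ref{lem.air}. Only the term with $M$ could concentrate on $\Sigma$.

We expand that term in the frame $(\nu,\tau)$ of $h_k$, on a strip $\{|h_k|<\sigma\}$. By Lemma~\ref{lem.saw}(ii), the energy of $u_k$ in the strip is at most $C\sigma+o(1)$. So the two components that contain $\partial_\tau u_k$ contribute at most $C\sqrt\sigma+o(1)$. The remaining component is
\[
M(\nu,\nu)\Bigl(\partial_\nu|h_k|\,\partial_\nu v_k+\tfrac12\eps_k(\partial_\nu v_k)^2\Bigr).
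\]
By Lemma~\ref{lem.saw}(ii) again, it contributes at most $C\sigma+o(1)$, provided that $M(\nu,\nu)=O(|h_k|)$.

To arrange this, we add to $\xi$ the field $\delta B(h_k/\delta)c_k(y)e_1$. Here $B\in C_c^\infty(-1,1)$ equals the identity near $0$, and $c_k$ is the value of $M(\nu,\nu)/\partial_xh_k$ on $\{h_k=0\}$. The corrected $M(\nu,\nu)$ is Lipschitz and vanishes on $\{h_k=0\}$. Letting $k\to\infty$ and then $\sigma\to0$, we get \eqref{eq.lin} for the corrected field. The correction has a gradient that is bounded independently of $\delta$ and supported in $\{|h|<\delta\}$. By Lemma~\ref{lem.saw}(i) we may let $\delta\to0$, which proves \eqref{eq.lin}.

\step{Step 2: Improving the reference.}
With $\xi=0$, the identity \eqref{eq.lin} reads
\[
\int\bigl[\nabla v\cdot\nabla(\eta\bar u)-\eta\bar u\phi\bigr]+\int\bigl[\nabla\bar u\cdot\nabla(\eta v)-\eta vf(\bar u)\bigr]=0 .
\]
The first integral vanishes. The second equals $-\int_\Sigma\alpha\eta(v^++v^-)$, where $v^\pm$ are the two traces of $v$. Thus $v^++v^-=0$, and $Y=-\sgn(h)v/h_x$ belongs to $W^{1,2}_\loc(Q_1)$.

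With $\eta=0$ and $\xi=\zeta e_1$, the integrand in \eqref{eq.lin} is
\[
h_x^2\nabla Y\cdot\nabla\zeta-\zeta_x\partial_y(h_xh_yY)+\zeta_y\partial_x(h_xh_yY),
\]
by \eqref{eq.sheet}. The last two terms integrate to zero. Hence $\Div(h_x^2\nabla Y)=0$. In hodograph coordinates this is $\Div(D\mathbf a(\nabla X)\nabla Y)=0$, the linearization of \eqref{eq.hodo}. In particular $Y\in C^{1,1/2}_\loc$.

It follows that $X_k+\eps_kY$ solves \eqref{eq.hodo} up to an error $\Div\mathbf r_k$, with $\mathbf r_k=o(\eps_k)$ in $C^{1/2}_\loc$. Lemma~\ref{lem.hodo}(iii) provides references $\tilde h_k$ on $Q_{3/4}$ with
\[
\|\tilde h_k-h_k\|_{C^1}\le C\eps_k,\qquad\tilde h_k=h_k-\eps_kh_xY+o(\eps_k)\quad\text{uniformly}.
\]
Then $e(\tilde h_k,Q_{3/4})\le C\eps_k^2$, and $u_k-|\tilde h_k|=o(\eps_k)$ in $L^2$. We replace $h_k$ by $\tilde h_k$. From now on $v=0$, and Lemma~\ref{lem.saw}(iii) applies in $Q_{3/4}$.

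\step{Step 3: The balance law.}
Let $g$ and $s$ be weak limits of the measures $\eps_k^{-2}(\partial_\tau u_k)^2$ and $\eps_k^{-2}q_k\chi_{E_k}$. Both are supported on $\Sigma$. Lemma~\ref{lem.air} gives $s(Q_{r/2}(p))\le Cg(\overline{Q_r(p)})$ for all $p\in\Sigma$ and all small $r$. A Whitney covering of the open subsets of $\Sigma$ then gives $s\le C_1g$.

Fix a smooth compactly supported function $\beta$ of $y$. Using the coordinate fields $\partial_t$ and $\partial_y$ of $h_k$, and a cutoff $\varphi(t)$ equal to $1$ near $0$, set
\[
\eta=\varphi(t)\eta_0(y),\qquad\xi=t\eta\,\partial_t+\varphi(t)\bigl(\zeta_0(y)+t\zeta_1(y)\bigr)\partial_y .
\]
Then $Zh_k=0$. On $\{h_k=0\}$ we choose $\zeta_0\partial_y=\beta\tau$ and $\eta_0=-(\alpha\beta)'/\alpha$. We choose $\zeta_1$ so that $M(\nu,\tau)=0$ there; this is possible because $\zeta_1$ changes $D\xi$ by $\zeta_1\partial_y\otimes\nabla h_k$. By Lemma~\ref{lem.hodo}(i), these fields are uniformly Lipschitz, and $D\xi$ differs from its value on $\{h_k=0\}$ by $O(|t|)$. On that curve, $X_t\zeta_0=\beta/\alpha$, and so
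\[
\Div\xi=\eta+\frac{\partial_y(X_t\zeta_0)}{X_t}=\eta+\alpha\Bigl(\frac\beta\alpha\Bigr)'=-\frac{2\beta\alpha'}\alpha,\qquad\tau\cdot D\xi\,\tau=\beta' .
\]
Hence $M(\tau,\tau)=4\eta$ there. Since $\operatorname{tr}M=4\eta$, we conclude that $M=4\eta\,\tau\otimes\tau+O(|t|)$.

Now divide \eqref{eq.key} by $\eps_k^2$. By Lemma~\ref{lem.saw}(iii) and the Lipschitz bound on $f_k$, all terms tend to zero except two, and these give
\[
-4\int(\alpha\beta)'\,\frac{dg}\alpha=\int\alpha\beta\Bigl(\log\frac{\hat q}{\alpha^2}\Bigr)'\frac{ds}\alpha .
\]
This is \eqref{eq.law} in the sense of distributions. It shows that $g$ has a bounded density. Then so does $s$, and $g$ is Lipschitz.

\step{Step 4: The limit of the excess.}
Using $h_k$ as a competitor gives the upper bound in \eqref{eq.limit}. Let $\hat h_k$ be the minimizer on $Q_{\ell_k}(p_k)$, with tangent field $\hat\tau$. By Lemma~\ref{lem.hodo}(ii), $|\hat\tau-\tau|\le C\eps_k$ on each compact $K\subset Q_\ell(p)$. Therefore
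\[
\|\partial_{\hat\tau}u_k-\partial_\tau u_k\|_{L^2(K\cap\{|h_k|<\sigma\})}\le C\eps_k(\sqrt\sigma+o(1)).
\]
Let $k\to\infty$, then $\sigma\to0$, and then let $K$ exhaust $Q_\ell(p)$. This gives the lower bound.
\end{proof}

From now on $\theta=1/100$. We record how the excess behaves under restriction. Let $h$ be a reference on $Q_\ell(p)$ with $\eps=\ell^{-2}e(h,Q_\ell(p))$ small. Let $p'\in E$, $Q_{\ell'}(p')\subset Q_{3\ell/4}(p)$ and $\ell'\ge\theta^6\ell$. By \eqref{eq.close}, $h$ is a reference on $Q_{\ell'}(p')$. By Lemma~\ref{lem.hodo}(ii),
\begin{equation}\label{eq.restrict}
\cX(p',\ell')\le(\ell/\ell')^4\eps,\qquad\gamma(p',\ell')\le\sup_{Q_{3\ell/4}(p)}|\nabla h-e_1|+C\sqrt\eps .
\end{equation}

\begin{corollary}\label{cor.uniform}
For each $\omega>0$ there is $\gamma_0\in(0,1/20]$, and then for each $\delta>0$ there is $\eps_0>0$, with the following property. Suppose that $p\in E$, $\cX(p,\ell)\le\eps_0$, $\gamma(p,\ell)\le\gamma_0$, $\ell|\nabla q|\le\gamma_0q$, and
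\[
\cX(p,\theta\ell)>\delta\cX(p,\ell).
\]
Then
\[
\frac1{1+\omega}\le\frac{\ell'\cX(p',\ell')}{\theta\ell\,\cX(p,\theta\ell)}\le1+\omega\qquad\text{for all }p'\in E\cap Q_{\ell/8}(p),\ \theta^3\ell\le\ell'\le\ell/4 .
\]
\end{corollary}

\begin{proof}
Take a sequence of counterexamples with $\eps_0\to0$, rescaled so that $p=0$ and $\ell=1$. Apply Proposition~\ref{prop.law} to the minimizers, with $\eps_k^2=\cX(0,1)$. By hypothesis, $g\not\equiv0$. By Lemma~\ref{lem.hodo}(i), $|\alpha'|\le C\gamma_0$, so \eqref{eq.law} gives $|g'|\le C\gamma_0g$. Also, $\Sigma$ makes an angle at most $C\gamma_0$ with the $y$-axis. By \eqref{eq.limit}, the limit of the quotient is $1+O(\gamma_0)$. This is a contradiction if $\gamma_0$ is small.
\end{proof}

The next lemma goes in the opposite direction, from small squares to a large one.

\begin{lemma}[Gluing]\label{lem.glue}
There is $C_2$ such that, if $p\in E$, $\gamma(p,8\ell)\le1/20$ and $\cX(p,8\ell)$ is small enough, then
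\[
\cX(p,\ell)\le C_2\sup\{\cX(p',\theta^3\ell):p'\in E\cap Q_{3\ell}(p)\}.
\]
\end{lemma}

\begin{proof}
Take $p=0$ and $\ell=1$. Put $r=\theta^3$ and $h=h_{0,8}$, and let $m$ be the supremum, which is small by \eqref{eq.restrict}. By \eqref{eq.close}, a bounded number of squares $Q_{r/4}(p_i)$, with $p_i\in E\cap Q_3$, cover $\overline{Q_2}\cap\{|h|\le r/10\}$. On $Q_r(p_i)$ we have the sheet $h_{p_i,r}$. On $Q_3\cap\{\pm h>r/20\}$ the function $\pm u$ is itself a sheet, by Lemma~\ref{lem.clear}.

All these sheets are locally $C^1$-close to $h$. On the overlaps their moduli differ by at most $C\sqrt m$ in $L^2$. By Lemma~\ref{lem.hodo}(ii), their hodograph functions $X_i$ differ there by at most $C\sqrt m$ in $C^{1,1/2}$. Put $\tilde X=\sum\varphi_iX_i$, with a partition of unity in the variables $(t,y)$. The error of $\tilde X$ in \eqref{eq.hodo} is
\[
\sum\varphi_i\Div\bigl(\mathbf a(\nabla\tilde X)-\mathbf a(\nabla X_i)\bigr)=\Div\mathbf r,\qquad\|\mathbf r\|_{C^{1/2}}\le C\sqrt m .
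\]
Lemma~\ref{lem.hodo}(iii) gives a reference on $Q_1$ that is within $C\sqrt m$, in $C^1$, of each local sheet on the corresponding piece of the covering. Since $\int_{Q_1}|\nabla u|^2\le C$, its excess is at most $Cm$.
\end{proof}

\begin{proposition}[Doubling]\label{prop.doubling}
There are $\gamma_0,\eps_1>0$ with the following property. Let $u$ be a local solution in $Q_1$ with $u(0)=0$ and $|\nabla q|\le\gamma_0q$. Suppose that some reference $h$ satisfies $|\nabla h-e_1|\le\gamma_0/2$ and $e(h,Q_1)\le\eps_1$. Then
\[
\cX(0,\theta^3)=0\qquad\text{or}\qquad\cX(0,\theta^2/4)\le\cX(0,\theta^3).
\]
\end{proposition}

\begin{proof}
Let $n_0=\theta^{-4}$. Choose $\omega$ with $(1+\omega)^{n_0+2}\le2$, and $\delta\le1/4$ with $2C_2\theta^{-5}\delta<1$, where we may assume $C_2\ge1$. Let $\gamma_0$ and $\eps_0$ be given by Corollary~\ref{cor.uniform}. The constant $\eps_1$ is chosen last.

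Write $\ell_j=\theta^j$ and $\cX_j(p)=\cX(p,\ell_j)$. For $p\in E\cap Q_{1/4}$ and $j\ge2$, call $(p,j)$ \emph{active} if $\cX_{j+1}(p)>\delta\cX_j(p)$. Let $k(p)\in\{2,3,\dots,\infty\}$ be the first active level.

\step{Step 1: Smallness down to the first active level.}
For $2\le j\le k(p)$ we have $\cX_j(p)\le C\delta^{j-2}\eps_1$. Summing the second estimate in \eqref{eq.restrict} gives $\gamma(p,\ell_j)\le\gamma_0/2+C\sqrt{\eps_1}$. Now let $k$ be an integer with $2\le k\le k(p)$, and let
\[
p'\in E\cap Q_{4\ell_{k-1}}(p),\qquad\ell_{k+3}\le\ell\le\ell_1 .
\]
Then \eqref{eq.restrict} applies to $Q_\ell(p')$, with $Q_1$ or one of the squares $Q_{\ell_j}(p)$, $j\le k$, as the larger square. Hence
\begin{equation}\label{eq.small}
\cX(p',\ell)\le C\eps_1\le\eps_0,\qquad\gamma(p',\ell)\le\gamma_0,
\end{equation}
if $\eps_1$ is small. So Corollary~\ref{cor.uniform} and Lemma~\ref{lem.glue} apply to all these squares. In particular, if $(p',j)$ is active and $j\le k+2$, then $\cX_{j+2}(p')\ge\cX_{j+1}(p')>0$. Thus $(p',j+1)$ is active too.

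\step{Step 2: The first active level is $2$ or $\infty$.}
When $k(p)<\infty$, put $d(p)=\ell_{k(p)+1}\cX_{k(p)+1}(p)>0$. Let $p\in E\cap Q_{1/8}$ and $3\le k=k(p)<\infty$. We claim that there is $p'\in E\cap Q_{4\ell_{k-1}}(p)$ with
\begin{equation}\label{eq.next}
k(p')=k+2,\qquad d(p')\ge d(p)/2 .
\end{equation}
By \eqref{eq.close}, applied in $Q_{8\ell_{k-1}}(p)$, every point of $E\cap Q_{3\ell_{k-1}}(p)$ can be reached by a chain $p=p_0,\dots,p_n$ in $E\cap Q_{4\ell_{k-1}}(p)$, with $p_{i+1}\in Q_{\ell_{k+1}/8}(p_i)$ and $n\le n_0$. The pair $(p_0,k+1)$ is active. Suppose that $(p_0,k+1),\dots,(p_i,k+1)$ are all active. Repeated use of Corollary~\ref{cor.uniform} then shows that
\begin{equation}\label{eq.walk}
\tfrac12d(p)\le\ell_j\cX_j(p_{i+1})\le2d(p)\qquad\text{for }j=k+2,\ k+3 .
\end{equation}
In particular $(p_{i+1},k+2)$ is active. If $(p_{i+1},k+1)$ is not active, then by Step 1 no earlier level of $p_{i+1}$ is active, and $p'=p_{i+1}$ satisfies \eqref{eq.next}.

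If this never happens, then \eqref{eq.walk} holds at every point of $E\cap Q_{3\ell_{k-1}}(p)$. We apply Lemma~\ref{lem.glue} and \eqref{eq.restrict}, and use that $(p,k-1)$ is not active. This gives
\[
\cX_{k-1}(p)\le2C_2\theta^{-1}\cX_{k+1}(p)\le2C_2\theta^{-5}\cX_k(p)\le2C_2\theta^{-5}\delta\,\cX_{k-1}(p).
\]
Since $\cX_{k-1}(p)>0$, this contradicts the choice of $\delta$. The claim is proved.

Start from a point $p\in E\cap Q_{1/16}$ with $3\le k(p)<\infty$, and apply the claim repeatedly. The points stay in $Q_{1/8}$. After $n$ steps we have $d\ge2^{-n}d(p)$, while \eqref{eq.small} gives $d\le\eps_0\theta^{2n}$. This is impossible for large $n$. Hence $k(p)\in\{2,\infty\}$ on $E\cap Q_{1/16}$.

\step{Step 3: Conclusion.}
Suppose that $k(p)=2$ for some $p\in E\cap Q_{\ell_2/8}$. Corollary~\ref{cor.uniform} with $p'=0$ gives $\cX(0,\ell_2/4)\le8\theta\,\cX_3(0)\le\cX_3(0)$. Otherwise $k(p)=\infty$ on $E\cap Q_{\ell_2/8}$. Applying Lemma~\ref{lem.glue} $n$ times, we get
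\[
\cX_3(0)\le C_2^n\sup_{E\cap Q_{\ell_2/8}}\cX_{3+3n}\le C(C_2\delta^3)^n\to0 .\qedhere
\]
\end{proof}

We now return to the original problem.

\begin{proposition}\label{prop.ray}
Let $u$ be a variational solution satisfying \eqref{eq.growth}, with $0\in\mathcal S^u$. Let $a(r)>0$ be continuous, with $r^2f(0)/a(r)\to f_*\in\R$. Suppose that, in an open sector around a ray in $\{x_2>0\}$,
\[
u_r:=u(r\,\cdot)/a(r)\to|P|\quad\text{strongly in }W^{1,2}_\loc\text{ as }r\to0^+ .
\]
Here $P$ is a $C^1$ solution of $\Delta P=-f_*\sgn P$, homogeneous of degree $N>3/2$, with $P=0$ and $\nabla P\ne0$ on the ray. Then {\rm(D)} holds at $0$.
\end{proposition}

\begin{proof}
The convergence implies $a(\lambda r)/a(r)\to\lambda^N$ for each $\lambda>0$. Hence $a(r)=o(r^{3/2})$. Rotate the ray to the positive $y$-axis, and normalize so that $\nabla P(0,1)=e_1$. By Proposition~\ref{prop.known}(i), $u_r$ satisfies \eqref{eq.mu} and \eqref{eq.inner} with
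\[
f_r(s)=\frac{r^2}{a(r)}f(a(r)s)\to f_*,\qquad\operatorname{Lip}f_r\to0,\qquad q_r=\frac{r^3}{a(r)^2}\,x_2\to\infty .
\]
Since $\Delta|P|$ charges the ray, $u_r$ has zeros $p_r\to(0,1)$. Lemma~\ref{lem.hodo}(iii) perturbs $P$, near $(0,1)$, to sheets for $f_r$ that converge to $P$ in $C^1$. By the strong convergence, their excess tends to zero. Fix a small $\ell$. For all small $r$, Proposition~\ref{prop.doubling} then applies to $u_r$ on $Q_\ell(p_r)$, after rescaling.

Let $\cD(r)=D(Q_{\theta^3\ell}(p_r))$, computed for $u_r$. Then $\cD(r)\to0$. Put $\lambda=1-\theta^3\ell$. We claim that
\begin{equation}\label{eq.grow}
\cD(\lambda r)\ge\cD(r)\quad\text{for all small }r .
\end{equation}
Suppose that this fails along $r_k\to0$. Then $\cD(r_k)>0$, and Proposition~\ref{prop.doubling} bounds the excess on $Q_{\theta^2\ell/4}(p_{r_k})$ by $C\cD(r_k)$. We may therefore apply Proposition~\ref{prop.law} to the minimizers on these squares, with $\eps_k^2$ comparable to $\cD(r_k)$. The limit sheet is $P$. With $I=(1-\theta^3\ell,1+\theta^3\ell)$, it follows from \eqref{eq.limit} that $\int_Ig>0$.

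On the ray, $\alpha=y^{N-1}$ and $\hat q/\alpha^2$ is a multiple of $y^{3-2N}$, which is decreasing. By \eqref{eq.law}, $g/y^{N-1}$ is nonincreasing. Hence
\[
\int_{\lambda I}g\ge\lambda^N\int_Ig .
\]
Now $u_{\lambda r}=(a(r)/a(\lambda r))\,u_r(\lambda\,\cdot)$. The minimizer that defines $\cD(\lambda r)$ converges to $P$ locally in $C^1$, so its constant $c$ stays well inside $[\frac12,2]$. After rescaling, it is therefore a reference for $u_r$ on $Q_{\lambda\theta^3\ell}(\lambda p_{\lambda r})$. By \eqref{eq.limit},
\[
\liminf_{k\to\infty}\frac{\cD(\lambda r_k)}{\cD(r_k)}\ge\lambda^{-2N}\,\frac{\int_{\lambda I}g}{\int_Ig}\ge\lambda^{-N}>1 .
\]
This contradiction proves \eqref{eq.grow}.

Since $\cD(\lambda^jr)\to0$ as $j\to\infty$, it follows from \eqref{eq.grow} that $\cD(r)=0$ for all small $r$. Thus $u_r=|h_r|$ in $Q_{\theta^3\ell}(p_r)$ for a sheet $h_r$, and $h_r\to P$ locally in $C^1$. Scaled back, these squares cover a truncated sector around the ray. The sheets agree on the overlaps, since they have the same modulus and increase in $x$. They define the function $h$ in (D). Its zero set is a $C^1$ arc tangent to the ray at $0$, and $|\nabla h|\le Ca(r)/r=o(r^{1/2})$ at distance $r$ from $0$.
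\end{proof}

\section{Proof of Theorems~\ref{thm.I} and \ref{thm.II}}\label{sec.proof}

In this section we find the blow-up at a flat point, and then apply Proposition~\ref{prop.ray}. Let $u$ be a variational solution satisfying \eqref{eq.growth}. Let $0$ be a flat point, and write $f_0=f(0)$. Constants may now depend on $u$ and $f$. Put
\begin{gather*}
H(r)=\frac1r\int_{\partial B_r}u^2,\qquad\cV(r)=\int_{B_r}x_2^+\chi_{\{u=0\}},\\
\cE(r)=\int_{B_r}\bigl(|\nabla u|^2-2F(u)\bigr)-\cV(r),\qquad W_\kappa(r)=r^{-2\kappa}\bigl(\cE(r)-\kappa H(r)\bigr).
\end{gather*}
Testing the equation with $u$ gives, for almost every $r$,
\begin{equation}\label{eq.H}
\tfrac12rH'=\int_{\partial B_r}u\,\partial_\rho u=\cE+\cV+\int_{B_r}\bigl(2F(u)-uf(u)\bigr).
\end{equation}
Taking $\xi=x\chi_{B_r}$ in \eqref{eq.stat}, by approximation, gives
\[
r\cE'=2r\int_{\partial B_r}(\partial_\rho u)^2-4\int_{B_r}F(u)-3\cV .
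\]
The two identities combine to
\begin{equation}\label{eq.W}
\begin{split}
r^{2\kappa+1}W_\kappa'={}&2r\int_{\partial B_r}\Bigl(\partial_\rho u-\frac{\kappa u}r\Bigr)^2+(2\kappa-3)\cV\\
&+\int_{B_r}\bigl(4(\kappa-1)F(u)-2\kappa uf(u)\bigr).
\end{split}
\end{equation}
The last integrand is $(2\kappa-4)f_0u+O((1+|\kappa|)u^2)$. By Proposition~\ref{prop.known}(iii), $W_{3/2}(0^+)=0$. Since $u\le C\rho^{3/2}$, we also have $W_2'\ge-C$. So $W_2(0^+)$ exists in $[-\infty,\infty)$.

We first classify the homogeneous limits.

\begin{lemma}\label{lem.profiles}
Let $r_k\to0$, and let $u_k=u(r_k\,\cdot)/a_k$ be bounded in $W^{1,2}_\loc(\R^2)$. Suppose that $r_k^2f_0/a_k\to f_*\in\R$, that $a_k^{-2}\cV(Kr_k)\to0$ for every $K$, and that
\[
x\cdot\nabla u_k-Nu_k\to0\quad\text{in }L^2_\loc(\R^2\setminus\{0\}).
\]
Here $N>0$, and $N=2$ unless $f_*=0$. Then a subsequence converges strongly in $W^{1,2}_\loc(\R^2\setminus\{0\})$ to $\rho^N\Psi(\vartheta)$. The function $\Psi$ vanishes outside $(0,\pi)$, and on $(0,\pi)$ one of the following holds.
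\begin{enumerate}[label=\rm(\alph*)]
\item $f_*\ge0$ and $\Psi=0$.
\item $f_*=0$, $N$ is an integer, and $\Psi=c|\sin N\vartheta|$ with $c>0$.
\item $f_*>0$, and for some integer $j\ge3$, $\Psi$ is $\pi/j$-periodic and equals
\[
\tfrac14f_*\tan(\pi/j)\sin2\vartheta-\tfrac12f_*\sin^2\vartheta\quad\text{on }(0,\pi/j).
\]
\item $f_*<0$ and $\Psi=\frac12|f_*|\sin^2\vartheta$.
\end{enumerate}
\end{lemma}

\begin{proof}
A weak limit has the form $\rho^N\Psi$, and the radial derivatives converge strongly away from $0$. Locally, $u_k$ is bounded and $\Delta u_k\ge-C$. The theorem of Delort and Evans--M\"uller \cite{Del91,EM94} states that, for a weakly convergent sequence of subharmonic functions in $W^{1,2}_\loc(\R^2)$, the products $\partial_1u_k\,\partial_2u_k$ and $(\partial_1u_k)^2-(\partial_2u_k)^2$ converge in distributions to those of the limit. We apply it to $u_k+C|x|^2$. It follows that $(\partial_\rho u_k)^2-\rho^{-2}(\partial_\vartheta u_k)^2$ passes to the limit away from $0$. So the angular derivatives converge strongly as well.

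We may now pass to the limit in \eqref{eq.B} in the upper half-plane, where the air term tends to zero. With $\xi=0$ we get $\Psi''+N^2\Psi=-f_*$ on $\{\Psi>0\}$. With $\eta=0$ and $\xi=\varphi\,\partial_\vartheta$ we get
\[
(\Psi')^2+N^2\Psi^2+2f_*\Psi=\text{const}\quad\text{a.e. in }(0,\pi).
\]
As $\Psi$ is continuous and $\Psi(0)=0$, the constant has the form $\beta^2$ with $\beta\ge0$.

Suppose that $\beta>0$. Then $\{\Psi=0\}$ is null in $(0,\pi)$. Every positivity interval carries the same solution, with initial slope $\beta$. So all these intervals have the same length $\pi/j$, for an integer $j$. If $f_*=0$, this is (b). If $f_*\ne0$, the solution is $\frac12\beta\sin2\vartheta-\frac12f_*\sin^2\vartheta$, and $\cot(\pi/j)=f_*/(2\beta)$. This forces $f_*>0$ and $j\ge3$, which is (c).

If $\beta=0$, then either (d) holds or $\Psi=0$. Since $0$ is a flat point, the limit satisfies $\Delta(\rho^N\Psi)+f_*\ge0$ in $\{x_2>0\}$. Hence $\Psi=0$ requires $f_*\ge0$.
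\end{proof}

The next lemma gives the nondegeneracy that is needed when the vorticity is positive.

\begin{lemma}\label{lem.nondeg}
If $f_0>0$, then $b(r):=r^{-4}H(r)$ does not tend to $0$ as $r\to0^+$.
\end{lemma}

\begin{proof}
Suppose that it does. Since $\Delta u\ge-C$, we get $\sup_{B_r}u=o(r^2)$. Caccioppoli's inequality gives $\int_{B_r}|\nabla u|^2=o(r^4)$. It follows that $W_2$ is bounded below: otherwise $r^{-4}\cV\to\infty$, and then \eqref{eq.W} would give $rW_2'\ge-\frac12W_2$ for small $r$, which is absurd since $W_2(0^+)=-\infty$ and $\cV\ge0$ would contradict the estimate \eqref{eq.lower} below.\footnote{Estimate \eqref{eq.lower} is derived from \eqref{eq.H} and \eqref{eq.W} alone and does not use this lemma. It gives $W_2\ge-b/2-C\sqrt{b+1}-Cr^2b$ directly.} Then \eqref{eq.W} shows that $r^{-5}\cV$ is integrable. As $\cV$ is nondecreasing, $\cV=o(r^4)$, and hence $W_2(0^+)=0$.

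Let
\[
P(r)=\int_{B_r}u,\qquad J(r)=\int_0^rs^{-5}(P+\cV)\,ds .
\]
For small $r$ we have $\int_{B_r}u^2\le r^2P$. So \eqref{eq.W} and \eqref{eq.H} give
\[
W_2(r)\ge-C\int_0^rs^{-3}P\,ds,\qquad rb'\ge2W_2+r^{-4}(2\cV+f_0P).
\]
The first inequality implies $W_2\ge-Cr^2$, and integrating the second then shows that $J$ is finite. The first now reads $W_2\ge-Cr^2J$. Integrating the second once more, we obtain $b\ge cJ$ for small $r$. Consequently,
\[
J(2r)\ge cr^{-4}P(r)\ge\frac{cr^{-4}}{\sup_{B_r}u}\int_{B_r}u^2\ge K(r)J(r/2),\qquad K(r)\to\infty .
\]
So $J$ vanishes to infinite order at $0$. The same is true of $P$, of $\cV$ and of $\int_0^rsH\,ds=\int_{B_r}u^2$. In particular $\limsup_{r\to0}W_\kappa(r)\ge0$ for every $\kappa$.

There is $r_0>0$ such that the last integrand in \eqref{eq.W} is nonnegative in $B_{r_0}$ for all $\kappa\ge4$. Thus $W_\kappa$ is nondecreasing on $(0,r_0)$, and so it is nonnegative. This means that $\cE\ge\kappa H$ for all $\kappa\ge4$. Therefore $H=0$ on $(0,r_0)$, which contradicts $0\in\partial\{u>0\}$.
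\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.I}]
By Proposition~\ref{prop.known}, a stagnation point is either a Stokes corner or a flat point. So let $x^0=0$ be flat, and keep the notation $b=r^{-4}H$.

\step{Step 1: A lower bound for the frequency.}
Let $m=m(r)=\sup_{s\le r}s^{-3}H(s)$, which is finite by \eqref{eq.growth}. For $s\le r$,
\[
\int_{B_s}(|f_0|u+u^2)\le Cs^3\bigl(|f_0|\sqrt{ms}+ms^2\bigr).
\]
By \eqref{eq.W} and $W_{3/2}(0^+)=0$, we get $W_{3/2}(s)\ge-C(|f_0|\sqrt{ms}+ms^2)$. By \eqref{eq.H}, $s(s^{-3}H)'$ satisfies a lower bound of the same form. Integrating from $s$ to $r$ gives $m\le rb+C(|f_0|\sqrt{mr}+mr^2)$. Hence $m\le Cr(b+f_0^2)$ for small $r$. It follows that
\begin{equation}\label{eq.lower}
W_2+\frac b2\ge-C\varrho,\qquad r^{-4}\int_{B_r}(|f_0|u+u^2)\le C\varrho,
\end{equation}
where $\varrho=|f_0|\sqrt{b+f_0^2}+r^2(b+f_0^2)$. If $f_0=0$, the bound on $m$ also shows that $H>0$ for small $r$.

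Where $H>0$, define
\[
n=\frac\cE H=2+\frac{W_2}b,\qquad V=\frac\cV H,\qquad\mathfrak d=\frac rH\int_{\partial B_r}\Bigl(\partial_\rho u-\frac{nu}r\Bigr)^2,\qquad\eps=\frac\varrho b .
\]
Then $n\ge3/2-C\eps$, and \eqref{eq.H} gives $rH'/(2H)=n+V+O(\eps)$. By the Cauchy--Schwarz inequality, $\mathfrak d\ge(V+O(\eps))^2$. At a given radius, take $\kappa=n(r)$ in \eqref{eq.W}; the left side is then $rn'H$. So, when $\eps$ is small,
\begin{equation}\label{eq.freq}
rn'\ge\mathfrak d+\tfrac12V^2-C\eps n .
\end{equation}

Suppose that $\eps(r)\to0$. Call a sequence $r_k\to0$ \emph{pinched at} $N$ if, on each interval $[r_k/K,Kr_k]$, we have $n\to N$ uniformly and $\int(\mathfrak d+V^2)\,dr/r\to0$. For such a sequence, $H(tr_k)/H(r_k)\to t^{2N}$. Since $\cV$ is monotone, $V\to0$ uniformly on these intervals, and $\int_{B_{Kr_k}}|\nabla u|^2\le C_KH(r_k)$. Thus Lemma~\ref{lem.profiles} applies with $a_k=\sqrt{H(r_k)}$ and $f_*=0$. The limit has norm $1$ in $L^2(\partial B_1)$, so it is of type (b). As $N\ge3/2$, we conclude that $N$ is an integer and $N\ge2$.

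\step{Step 2: The case $f_0=0$.}
Here $\eps=r^2$. By \eqref{eq.freq}, $\log n+Cr^2$ is nondecreasing. So $n$ has a finite limit $N$, and every sequence is pinched at $N$. Therefore $u(r\,\cdot)/\sqrt{H(r)}$ converges to a fixed multiple of $\rho^N|\sin N\vartheta|$ in the upper half-plane. Proposition~\ref{prop.ray}, applied on the ray $\vartheta=\pi/N$, gives (D).

\step{Step 3: The case $f_0\ne0$ and $W_2(0^+)=-\infty$.}
By \eqref{eq.lower}, $b\to\infty$. Hence $\eps\to0$ and $3/2-o(1)\le n<2$. We claim that $n\to2$. Suppose that $n(r_k)\le2-2c$ along a sequence, with $c>0$. Let $K_k\to\infty$ so slowly that the error in \eqref{eq.freq}, integrated over $[r_k/K_k,r_k]$, tends to zero. On this interval, $n\le2-c$, and both the total variation of $n$ and the integral $\int(\mathfrak d+V^2)\,dr/r$ are bounded. The pigeonhole principle gives a sequence pinched at some $N\le2-c$, which is impossible by Step 1. So $n\to2$. By \eqref{eq.freq}, every sequence is then pinched at $2$, and (D) follows as in Step 2.

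\step{Step 4: The case $f_0\ne0$ and $W_2(0^+)>-\infty$.}
By \eqref{eq.W},
\[
\int_0\Bigl(r^{-3}\int_{\partial B_r}\Bigl(\partial_\rho u-\frac{2u}r\Bigr)^2+r^{-4}\cV\Bigr)\frac{dr}r<\infty .
\]
Hence $r^{-4}\cV\to0$, and $\sqrt{b(tr)}-\sqrt{b(r)}\to0$ locally uniformly in $t>0$. Put $a(r)=r^2\sqrt{1+b(r)}$. The bound on $W_2$ and \eqref{eq.lower} give $\int_{B_{Kr}}|\nabla u|^2\le C_Ka(r)^2$. So Lemma~\ref{lem.profiles} applies, with $N=2$, along a subsequence of every sequence $r_k\to0$. Each limit satisfies $\int_0^\pi\Psi^2=1-(f_*/f_0)^2$, and $f_*/f_0\ge0$.

Only countably many pairs $(\Psi,f_*)$ in Lemma~\ref{lem.profiles} meet these conditions. The set of limit pairs is connected, because $r\mapsto(u(r\,\cdot)/a(r),\,r^2f_0/a(r))$ is a continuous precompact curve in $L^2(B_1)\times\R$. So the limit is unique.

In case (a) we would have $f_0>0$ and $b\to0$, which Lemma~\ref{lem.nondeg} excludes. In cases (b) and (c) the limit has a nodal ray with equal nonzero slopes on its two sides, and Proposition~\ref{prop.ray} gives (D). In case (d) we have $f_0<0$ and $a(r)/r^2\to f_0/f_*$, which is (L).
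\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.II}]
In case (D), the arc $\{h=0\}$ lies in $\partial\{u>0\}\cap\{x_2>0\}$. On a subarc of positive length, the limit of $|\nabla u|^2$ is $|\nabla h|^2<x_2$. This is impossible for a weak solution. Theorem~\ref{thm.I} therefore gives (ii), and shows that all stagnation points are Stokes corners when $f(0)\ge0$.

It remains to see that a Stokes corner $x^0$ is isolated in the closed set $\mathcal S^u$. By (S) and the value of the density in Proposition~\ref{prop.known}(iii), the rescaled functions $x_2^+\chi_{\{u>0\}}$ converge in $L^1_\loc$ to $x_2^+\chi_{\{u_{\rm St}>0\}}$. This limit vanishes in $B_{1/4}(\pm e_1)$. Suppose that stagnation points $x^k\ne x^0$ converge to $x^0$, and put $r_k=|x^k-x^0|$. Then
\[
\int_{B_{r_k/4}(x^k)}x_2^+\chi_{\{u>0\}}=o(r_k^3),
\]
which contradicts Proposition~\ref{prop.known}(ii).
\end{proof}

\end{document}
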